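\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Pair correlation for balls]{Poisson pair correlation for the eigenvalues of balls in $\mathbb{R}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of the unit ball in $\R^d$ ($d\ge2$), listed without the multiplicities forced by rotations. We prove that for all $a<b$
\[
\frac1N\,\#\Big\{i\ne j\le N:\ a\le\frac{\lambda_i-\lambda_j}{8}\le b\Big\}\longrightarrow b-a
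\]
as $N\to\infty$. This is the Berry--Tabor conjecture for the pair correlation of the disk and of all balls. It determines the mean square of the increments of the Weyl remainder on the scale of the level spacing.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathscr B$ be the unit ball in $\R^d$, $d\ge2$, and let $\mathscr N_{\mathscr B}(\mu)$ count its Dirichlet eigenvalues up to $\mu^2$. The remainder in the two-term Weyl formula is
\[
\mathscr R_{\mathscr B}(\mu)=\mathscr N_{\mathscr B}(\mu)-\frac{\mu^d}{2^{d}\,\Gamma(d/2+1)^{2}}+\frac{\mu^{d-1}}{2(d-1)!}.
\]
The eigenvalues are the squares of the Bessel zeros $j_{\nu,k}$ with $\nu=n+d/2-1$, $n\ge0$, $k\ge1$. Each is repeated as many times as there are independent spherical harmonics of degree $n$. We list these squares once for every pair $(n,k)$, as
\[
\lambda_1\le\lambda_2\le\lambda_3\le\cdots .
\]
Then $\lambda_i\sim8i$ in every dimension.

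Following Colin de Verdi\`ere \cite{CdV}, Guo \cite{Guo} matched the $\lambda_i$ with points of a planar lattice and obtained $\mathscr R_{\mathscr B}(\mu)=O_\epsilon(\mu^{d-2+131/208+\epsilon})$. The exponent was lowered in \cite{GJWY}, and it cannot go below $d-3/2$ by \cite{EPT}. Such bounds do not resolve individual eigenvalues. On that finer scale the central prediction is the conjecture of Berry and Tabor \cite{BT}: once symmetries are removed, the levels of a typical integrable system behave like a Poisson process. The disk is one of its standard test cases.

The conjecture has been verified for the pair correlation of several spectra given by quadratic polynomials. See Sarnak \cite{Sar} for almost every flat torus, Eskin, Margulis and Mozes \cite{EMM2} for Diophantine tori, and \cite{Mar,MM,KMW,Lut} for related models. Sinai \cite{Sin} and Major \cite{Maj} treated lattice points near random curves of low regularity. We know of no earlier result for a billiard with curved boundary. Our purpose is to settle the case of the ball.

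\begin{theorem}\label{main}
For every $d\ge2$ and all real $a<b$,
\[
\lim_{N\to\infty}\frac1N\,\#\Big\{(i,j):\ i\ne j,\ i,j\le N,\ a\le\frac{\lambda_i-\lambda_j}{8}\le b\Big\}=b-a .
\]
\end{theorem}

No parameter is averaged and no Diophantine condition is assumed. The theorem shows in particular that there are arbitrarily small positive gaps between the $\lambda_i$. For the Weyl remainder it has the following consequence.

\begin{corollary}\label{cor}
For every $L>0$,
\begin{multline*}
\lim_{T\to\infty}\frac1T\int_1^T\lambda^{2-d}\,\big|\mathscr R_{\mathscr B}(\sqrt{\lambda+L})-\mathscr R_{\mathscr B}(\sqrt\lambda)\big|^2\dd\lambda\\
=\frac{2L}{\pi\,((d-2)!)^2}\int_0^{\pi/2}\cos^{2d-4}t\,\sin^2t\dd t .
\end{multline*}
For the disk the limit is $L/2$.
\end{corollary}

The analogue of Theorem \ref{main} for a square is false, because integers have too many representations as sums of two squares. So the lattice problem of the disk differs from the Gauss circle problem at this scale. We do not obtain a rate of convergence, higher correlations or the gap distribution. The pointwise bound $O_\epsilon(\mu^{1/2+\epsilon})$ for the disk, suggested in \cite{Guo}, remains open.

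A pair of close eigenvalues of size $X^2$ corresponds to a lattice point in $\R^4$ of size $X$ within distance $1/X$ of a cone over a curved surface. This lies just outside the range of Huang's asymptotic formula \cite{Hua} for rational points near hypersurfaces. We express the count as an average over a two-parameter family of lattices, as is customary for points near manifolds (see \cite{BY}). On small scales this family follows orbits of $SO(2,2)$, the symmetry group of a quadric that osculates the surface.

Our tools are those of \cite{EMM1,EMM2}: height functions, Ratner's theorem \cite{Rat}, and the linearization method of Dani and Margulis \cite{DM}. Shah \cite{Sha} applied the last two to expanding curves. The main difficulty, as in \cite{EMM2}, comes from two-dimensional sublattices of small covolume, and our covering by rectangles is inspired by that paper. The new point is that the geometry of the surface replaces the Diophantine condition. The surface is not a quadric, and it contains just two straight lines, which account for the symmetries. This forces every other short sublattice to grow quickly along an asymptotic curve.

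We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Lebesgue measure is denoted by $|\cdot|$.

Section \ref{sec2} records the approximations of Bessel zeros that we need, and Section \ref{sec3} introduces the family of lattices. Section \ref{sec4} bounds the contribution of degenerate lattices, and Section \ref{sec5} proves equidistribution. The results above are deduced in Section \ref{sec6}.

\section{Zeros of Bessel functions}\label{sec2}

We use the curve
\[
\gamma(t)=\Big(\cos t,\ \frac{\sin t-t\cos t}{\pi}\Big),\qquad 0<t<\pi .
\]
With $M(a,b)=(-a,a+b)$, direct computation gives
\begin{equation}\label{gamma}
\det(\gamma,\gamma')=\frac{\sin^2t}{\pi},\qquad \gamma''=\gamma+2\cot t\,\gamma',\qquad \gamma(\pi-t)=M\gamma(t).
\end{equation}
To $\lambda_i=j_{\nu,k}^2$ we attach the point
\[
z_i=(\nu,k-1/4)=r_i\gamma(t_i),\qquad r_i>0,\quad 0<t_i\le\pi/2 .
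\]
This determines $r_i$ and $t_i$, and $k\asymp r_it_i^3$.

\begin{lemma}\label{zeros}
We have
\begin{equation}\label{z1}
\sqrt{\lambda_i}=r_i+O\big(r_i^{-1}t_i^{-4}\big).
\end{equation}
There is also a continuous function $h$ on $(0,\pi/2)$ such that
\begin{equation}\label{z2}
\lambda_i=r_i^2+h(t_i)+o(1)\qquad(i\to\infty),
\end{equation}
uniformly for $t_i$ in compact subsets of $(0,\pi/2)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.6]{Guo}, $j_{\nu,k}=r_i+O(r_i^{1/3}k^{-4/3})$, which is \eqref{z1}. For \eqref{z2} see Appendix \ref{appA}.
\end{proof}

In particular $\lambda_i\sim r_i^2$. Counting lattice points in sectors gives, for continuous $\chi$,
\begin{equation}\label{one}
\lim_{T\to\infty}\frac1T\sum_{\lambda_i\le T}\chi(t_i)=\int_0^{\pi/2}\chi\dd m,\qquad \dd m=\frac{\sin^2t}{2\pi}\dd t .
\end{equation}
The measure $m$ has mass $1/8$ on $[0,\pi/2]$.

\section{Pair counting to lattice counting}\label{sec3}

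We describe a pair of directions by $t=\rho s_1$ and $t'=\rho s_2$, where $s_1=x_1+x_2$ and $s_2=x_1-x_2$. Let $\cD$ be the set of $x=(x_1,x_2)$ with $s_1,s_2\in J$. There are two cases:
\begin{enumerate}
\item[(I)] $\rho=1$ and $J$ is a compact interval in $(0,\pi)$;
\item[(II)] $0<\rho\le1/4$ and $J=[1,2]$.
\end{enumerate}
Case (II) serves for the eigenvalues with small $t_i$. Constants may depend on $J$ but never on $\rho$. All estimates hold equally on a fixed small neighborhood of $\cD$, and we use this without comment.

Define a basis of $\R^2\times\R^2$ by
\[
e_0=(\gamma(\rho s_1),\gamma(\rho s_2)),\quad e_1=\partial_1e_0,\quad e_2=\partial_2e_0,\quad e_3=\rho^2(\gamma(\rho s_1),-\gamma(\rho s_2)),
\]
where $\partial_i=\partial/\partial x_i$. Put $c_1=\rho(\cot\rho s_1+\cot\rho s_2)$ and $c_2=\rho(\cot\rho s_1-\cot\rho s_2)$. By \eqref{gamma}, for $\{i,j\}=\{1,2\}$,
\begin{equation}\label{frame}
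\begin{aligned}
\partial_ie_0&=e_i,&\qquad \partial_ie_i&=\rho^2e_0+c_ie_i+c_je_j,\\
\partial_ie_3&=\rho^2e_j,&\qquad \partial_ie_j&=e_3+c_je_i+c_ie_j .
\end{aligned}
\end{equation}
The functions $c_i$ and all their derivatives are bounded, and
\begin{equation}\label{cfacts}
|\partial_ic_i|\asymp1,\qquad |c_2|\asymp|x_2|,\qquad
|c_1|\asymp\begin{cases}|x_1-\pi/2|&\text{in case (I),}\\ 1&\text{in case (II).}\end{cases}
\end{equation}
Let $E(x)$ be the matrix with columns $e_0,\dots,e_3$. We orient $\R^2\times\R^2$ so that
\[
\det E=4\pi^{-2}\rho^4\sin^2(\rho s_1)\sin^2(\rho s_2)\asymp\rho^8 .
\]
For $Q\ge1$ set
\[
g_Q=\operatorname{diag}(Q^{-1},1,1,Q),\qquad v_Q(x)=(\det E)^{1/4}g_QE(x)^{-1},\qquad \Lambda_Q(x)=v_Q(x)\Z^4 .
\]
Thus $v_Q(x)$ lies in $G=SL_4(\R)$.

Let $\mathbf b_0,\dots,\mathbf b_3$ be the standard basis. For $\{i,j\}=\{1,2\}$, let $N_i$ send $\mathbf b_0$ to $\mathbf b_i$, $\mathbf b_j$ to $\mathbf b_3$, and the other two basis vectors to $0$. Put $u_y=\exp(-y_1N_1-y_2N_2)$. Then \eqref{frame} gives
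\begin{equation}\label{ode}
\partial_iv_Q=(-QN_i+O(1))v_Q .
\end{equation}
Consequently, for bounded $y$,
\begin{equation}\label{cocycle}
v_Q(x+y/Q)=(u_y+O(1/Q))\,v_Q(x).
\end{equation}
Both $g_Q$ and $u_y$ belong to the group $H=SO(q_0)^\circ$, where
\[
q_0(\xi)=4(\xi_0\xi_3-\xi_1\xi_2).
\]
This group is the image of $SL_2(\R)\times SL_2(\R)$ acting on $\R^4=\R^2\otimes\R^2$, and $N_i$ comes from the $i$th factor.

\begin{lemma}\label{coord}
Let $z=(r\gamma(\rho s_1'),r'\gamma(\rho s_2'))$ with $r,r'\asymp X$. Let $x'$ correspond to $(s_1',s_2')$, and suppose that $|x'-x|\lesssim1/Q$.
\begin{enumerate}
\item If $Q\asymp X\rho^3$ and $|r-r'|\lesssim X^{-1}\rho^{-4}$, then $|v_Q(x)z|\lesssim1/\rho$.
\item If $\rho=1$, $Q=X$ and $|r-r'|\lesssim1/X$, then $\xi=g_XE(x)^{-1}z$ satisfies, with errors $O(1/X)$,
\[
\xi_0\approx r/X,\qquad \xi_i/\xi_0\approx X(x_i'-x_i)\quad(i=1,2),\qquad q_0(\xi)\approx r^2-r'^2 .
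\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=E(x)^{-1}z$, $\delta_+=s_1'-s_1$, $\delta_-=s_2'-s_2$, $r_+=r$ and $r_-=r'$. Taylor's formula and the differential equation in \eqref{gamma} give
\begin{equation}\label{taylor}
\eta_0\pm\rho^2\eta_3=r_\pm\big(1+\tfrac12\rho^2\delta_\pm^2+O(\rho^2Q^{-3})\big),\qquad
\eta_1\pm\eta_2=r_\pm\big(\delta_\pm+O(Q^{-2})\big).
\end{equation}
In (1) this yields $\eta_0\lesssim X$, $\eta_1,\eta_2\lesssim X/Q$ and $\eta_3\lesssim X/Q^2$. Hence $|v_Qz|\lesssim\rho^2X/Q\asymp1/\rho$.

In (2) it yields $\eta_0=r+O(1/X)$ and $\eta_i=r(x'_i-x_i)+O(1/X)$, as well as
\[
2\eta_3=r-r'+2r(x_1'-x_1)(x_2'-x_2)+O(X^{-2}).
\]
The three formulas follow.
\end{proof}

We call the rational planes
\[
\cP_1=\{(z,z):z\in\R^2\},\qquad \cP_2=\{(z,Mz):z\in\R^2\}
\]
\emph{exceptional}. The first is spanned by $e_0,e_1$ when $x_2=0$. The second is spanned by $e_0,e_2$ when $\rho=1$ and $x_1=\pi/2$. A point $(z_i,z_j)$ with $i\neq j$ lies in neither, since the first coordinates of $z_i$ and $z_j$ are nonnegative.

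For a unimodular lattice $\Lambda$ and a subspace $L$ spanned by vectors of $\Lambda$, let $d(L)$ be the covolume of $\Lambda\cap L$ in $L$. Let $\alpha_i(\Lambda)$ be the maximum of $1/d(L)$ over such subspaces of dimension $i$, so that $\alpha_0=\alpha_4=1$. We will use the inequality \cite[Lemma 5.6]{EMM1}
\begin{equation}\label{submod}
d(L)\,d(L')\ge d(L\cap L')\,d(L+L').
\end{equation}
For $\Lambda=\Lambda_Q(x)$, define $\alpha_2^*$ in the same way as $\alpha_2$, but omit the images of $\cP_1$ and $\cP_2$. Put
\[
\alpha^*(Q,x)=1+\alpha_1+\alpha_2^*+\alpha_3 .
\]
If the lattice points of norm at most $s$ span $L$, their number is $O(s^{\dim L}/d(L))$. Therefore, for $s\ge1$,
\begin{align}
\#\{z\in\Z^4:|v_Q(x)z|\le s\}&\lesssim\sum_{i=0}^4s^i\alpha_i(\Lambda_Q(x)),\label{count1}\\
\#\{z\in\Z^4\setminus(\cP_1\cup\cP_2):|v_Q(x)z|\le s\}&\lesssim s^4\alpha^*(Q,x).\label{count2}
\end{align}

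Now fix $\Sigma\subset\cD$ and $Q\asymp X\rho^3$. Let $\Sigma'$ be the $c/Q$-neighborhood of $\Sigma$, for a small $c>0$. Consider the points $z\in(\frac14\Z)^4$ as in Lemma \ref{coord}(1) with $x'\in\Sigma$. For each of them $|v_Q(x)4z|\lesssim1/\rho$ on a set of $x\in\Sigma'$ of measure $\gtrsim Q^{-2}$. So the number $P$ of these points, and the number $P^*$ of those outside $\cP_1\cup\cP_2$, satisfy
\begin{equation}\label{pairs}
P\lesssim Q^2\sum_{i=0}^4\rho^{-i}\int_{\Sigma'}\alpha_i(\Lambda_Q(x))\dd x,\qquad
P^*\lesssim Q^2\rho^{-4}\int_{\Sigma'}\alpha^*(Q,x)\dd x .
\end{equation}

\section{Short vectors and short planes}\label{sec4}

The following bound is an adaptation of \cite[Section 5]{EMM1}. We prove it in Appendix \ref{appB}.

\begin{lemma}\label{moments}
For $0<\delta<1/4$ put $f=\alpha_1^{3/2}+\alpha_2^{1-\delta}+\alpha_3^{3/2}$. There is $c=c(\delta)>0$ such that
\[
\int_\cD f(\Lambda_Q(x))\dd x\lesssim_\delta1+Q^{-c}\rho^{-3}\qquad(Q\ge1).
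\]
Moreover $\alpha_2(\Lambda_Q(x))\lesssim Q\rho^{-2}$.
\end{lemma}

The exponent of $\alpha_2$ here is less than $1$, whereas we need an exponent greater than $1$. The rest of this section obtains one for $\alpha_2^*$.

We identify a rational plane with the primitive vector $\pm w\in\wedge^2\Z^4$ that represents it. Its covolume in $\Lambda_Q(x)$ is then $|v_Q(x)w|$. Write $\mathbf b_{ab}=\mathbf b_a\wedge\mathbf b_b$. The space $\wedge^2\R^4$ is the orthogonal sum of the $H$-invariant subspaces
\[
V_1=\langle\mathbf b_{02},\ \mathbf b_{03}+\mathbf b_{12},\ \mathbf b_{13}\rangle,\qquad
V_2=\langle\mathbf b_{01},\ \mathbf b_{03}-\mathbf b_{12},\ \mathbf b_{23}\rangle .
\]
On each of them $g_Q$ acts by $\operatorname{diag}(Q^{-1},1,Q)$. The operator $N_i$ annihilates the other summand. For $W\in V_i$, the $\mathbf b_{i3}$-coordinate of $\exp(-yN_i)W$ is a polynomial in $y$ of degree at most two, whose coefficients have norm $\asymp|W|$.

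We also need an elementary fact. Up to sign, the coordinates of $w$ in the basis $e_a\wedge e_b$ are determinants $w\wedge e_{a'}\wedge e_{b'}$ divided by $\det E$. As a function of $x_1$ or of $x_2$, each such determinant $p$ solves
\[
\partial^3(\partial^2+4\rho^2)^3p=0,
\]
by the formula for $\gamma$. Rescale an interval $I$ with $|I|\le1$ to unit length. The equation remains monic with bounded coefficients, so at every point $\max_{l\le8}|p^{(l)}|\asymp\sup_I|p|$. Together with van der Corput's sublevel set lemma, this gives
\begin{equation}\label{remez}
\sup_I|p^{(l)}|\lesssim_l|I|^{-l}\sup_I|p|,\qquad
\big|\{s\in I:|p(s)|\le\theta\sup_I|p|\}\big|\lesssim\theta^{1/8}|I|,
\end{equation}
where the second bound assumes $p\not\equiv0$.

\begin{lemma}\label{straight}
For every small $\ell>0$ there is $C$ with the following property. Let $Q\ge C\rho^{-4}$ and let $w$ be a rational plane. If $|v_Q(x)w|\le1$ on a segment of length $\ell$ that is centered in $\cD$ and parallel to a coordinate axis, then $w$ is exceptional.
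\end{lemma}

\begin{proof}
Assume first that the segment is parallel to the $x_1$-axis. Let $w_{ab}$ be the coordinates of $\rho^4w$ in the basis $e_a\wedge e_b$. They are comparable to the coordinates of $v_1(x)w$. By \eqref{ode} their norm is comparable to a single number $\omega$ throughout $\cD$. Since $\|v_1^{-1}\|\lesssim\rho^{-2}$, we have $\omega\gtrsim\rho^4$. Thus $\omega Q$ is as large as we please.

By hypothesis $w_{13}$ and $w_{23}$ are $O(1/Q)$ on the segment. By \eqref{remez}, so are their derivatives along it. Differentiate the constant vector $\sum w_{ab}\,e_a\wedge e_b$ by means of \eqref{frame}. With a prime for $\partial_1$, we find
\begin{align*}
w_{13}'+w_{03}+w_{12}+c_1w_{13}+c_2w_{23}&=0,\\
w_{03}'+w_{02}+\rho^2w_{13}&=0,\\
w_{12}'+w_{02}+2c_1w_{12}+\rho^2w_{13}&=0,\\
w_{02}'+c_2w_{01}+c_1w_{02}+\rho^2(w_{03}+w_{12})&=0 .
\end{align*}
Put $B=w_{03}$, and write $\equiv$ for equality up to functions that are $O(1/Q)$ together with their derivatives. The first equation gives $w_{12}\equiv-B$. The sum of the next two gives $w_{02}\equiv c_1B$, and then the second gives $B'\equiv-c_1B$. Substituting in the fourth, we arrive at
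\begin{equation}\label{rel}
w_{12}\equiv-B,\qquad w_{02}\equiv c_1B,\qquad c_1'B+c_2w_{01}\equiv0 .
\end{equation}

The Pl\"ucker relation $w_{01}w_{23}-w_{02}w_{13}+w_{03}w_{12}=0$ now shows that $B^2\lesssim\omega/Q$. Hence $|w_{01}|\asymp\omega$, and \eqref{rel} and \eqref{cfacts} give
\[
|x_2|\asymp|c_2|\lesssim1/Q_1,\qquad\text{where }Q_1=(\omega Q)^{1/2}.
\]
The same bounds say that $|v_{Q_1}(x)w|\lesssim Q_1/Q$ on the segment. By \eqref{ode} this persists when we translate the segment to the line $x_2=0$. So $w_{13}$ and $w_{23}$ are $O(1/Q)$ on the translated segment, and \eqref{rel} holds there too.

On that segment $c_2=0$ and $|c_1'|\asymp1$. Therefore all the $w_{ab}$ except $w_{01}$ are $O(1/Q)$. As $e_0,e_1$ span $\cP_1$, the integer vector $w$ is within $O(\rho^{-4}/Q)$ of the line $\wedge^2\cP_1$. For large $C$ it must lie on that line.

For a segment parallel to the $x_2$-axis, interchange the indices $1$ and $2$. We obtain $|c_1|\lesssim1/Q_1$, which is impossible in case (II). In case (I) we translate the segment to the line $x_1=\pi/2$ and conclude that $w$ represents $\cP_2$.
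\end{proof}

\begin{proposition}\label{tail}
There is $C_0\ge1$ such that, for $Q\ge C_0\rho^{-C_0}$ and $s\ge1$,
\[
|\{x\in\cD:\alpha^*(Q,x)\ge s\}|\lesssim s^{-1.01}.
\]
Hence $\int_\Sigma\alpha^*(Q,x)\dd x\lesssim|\Sigma|^{1/101}$ for measurable $\Sigma\subset\cD$.
\end{proposition}

\begin{proof}
Take $\delta=1/100$ in Lemma \ref{moments}. If $C_0$ is large, then for $Q^{4/5}\le Q'\le Q$ and $Y>0$ the lattices $\Lambda_{Q'}(x)$ satisfy
\begin{equation}\label{cheb}
|\{\alpha_1+\alpha_3\ge1/Y\}|\lesssim Y^{3/2},\qquad|\{\alpha_2\ge1/Y\}|\lesssim Y^{0.99}.
\end{equation}
This disposes of $\alpha_1$ and $\alpha_3$. For small $\epsilon$, let $\mathcal E$ be the set of $x\in\cD$ for which some nonexceptional plane $w=w(x)$ has $\epsilon/2<|v_Q(x)w|\le\epsilon$. It suffices to prove that $|\mathcal E|\lesssim\epsilon^{1.01}$.

By the last assertion of Lemma \ref{moments}, we may assume $\epsilon\ge Q^{-2}$. Put
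\[
R=\epsilon^{-1/10},\qquad Q'=Q/R .
\]
Then $Q'\ge Q^{4/5}\ge R^2$. For $x^0\in\mathcal E$ write
\[
W(x)=v_{Q'}(x)w(x^0)=W_1(x)+W_2(x),\qquad W_i\in V_i .
\]
The number $Y=|W(x^0)|$ lies between $\epsilon/(2R)$ and $R\epsilon$. We split $\mathcal E$ according to the dyadic size of $Y$, and according to which of $|W_1(x^0)|$, $|W_2(x^0)|$ is larger. By symmetry consider a part $\mathcal E_Y$ on which $|W_2(x^0)|\ge|W_1(x^0)|$. Set
\[
\theta=\epsilon/(RY),\qquad\text{so that }1/Q'\le R^{-2}\le\theta\le2 .
\]

\emph{A rectangle through $x^0$.} Partition the $x_2$-axis into intervals of length $1/Q'$, and let $I_2$ be the one containing $x_2^0$. Let $I_1$ be the largest interval centered at $x_1^0$, of length at most $\ell$, on which $|W(\cdot,x_2^0)|\le4Y$. By \eqref{ode} we have $|I_1|\gtrsim1/Q'$ and $|W|\lesssim Y$ on $I_1\times I_2$. Since $N_1V_2=N_2V_1=0$, the same equation gives
\begin{equation}\label{slow}
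|\partial_1W_2|+|\partial_2W_1|\lesssim Y\qquad\text{on }I_1\times I_2 .
\end{equation}
We fix $\ell$ so small that $W_2(\cdot,x_2^0)$ stays within $Y/2$ of $W_2(x^0)$ on $I_1$. There $Y/5\le|W_2|\le3Y/2$.

By Lemma \ref{straight} we have $|I_1|<\ell$. So $|W|=4Y$ at an endpoint of $I_1$, and at that point $|W_1|\ge2Y$. Let $A_i$ be the $\mathbf b_{i3}$-coordinate of $W$. Within distance $O(1/Q')$ of the endpoint, \eqref{cocycle} shows that $A_1$ is, up to $O(Y/Q')$, a quadratic polynomial in $Q'x_1$ with coefficients of norm $\asymp Y$. It follows that
\begin{equation}\label{supA}
\sup_{I_1}|A_1(\cdot,x_2^0)|\gtrsim Y .
\end{equation}

\emph{The density estimate.} Let $S$ be the set of $x\in I_1\times I_2$ with $|v_Q(x)w(x^0)|\le\epsilon$. On $S$ we have $|A_1|,|A_2|\le\epsilon/R=\theta Y$.

If $(x_1,x_2)\in S$, then $|A_1(x_1,x_2^0)|\lesssim\theta Y$ by \eqref{slow}. By \eqref{supA} and \eqref{remez}, such $x_1$ fill a proportion $O(\theta^{1/8})$ of $I_1$. Now fix $x_1$. Up to $O(Y/Q')=O(\theta Y)$, the function $A_2(x_1,\cdot)$ on $I_2$ is a quadratic polynomial in $Q'(x_2-x_2^0)$ with coefficients of norm $\asymp Y$. So the admissible $x_2$ fill a proportion $O(\theta^{1/2})$ of $I_2$. Altogether
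\begin{equation}\label{density}
|S|\lesssim\theta^{5/8}\,|I_1\times I_2| .
\end{equation}

\emph{Covering.} Let $\mathcal B$ be the set of $x$ for which $\Lambda_{Q'}(x)$ has two distinct planes of covolume at most $CY$, where $C$ is a large constant. As $Y$ is small, \eqref{submod} shows that these planes meet in a line and that $\alpha_1\alpha_3\gtrsim Y^{-2}$. Hence $|\mathcal B|\lesssim Y^{3/2}$ by \eqref{cheb}.

In each strip $\R\times I_2$ choose, among the rectangles just constructed, a subfamily of bounded overlap that covers the points of $\mathcal E_Y$ in the strip. This only requires the covering lemma for intervals. A point $x\in\mathcal E_Y\setminus\mathcal B$ in the rectangle of $x^0$ has $w(x)=\pm w(x^0)$, so it belongs to the corresponding set $S$. Moreover $\alpha_2(\Lambda_{Q'})\gtrsim1/Y$ on all the rectangles. From \eqref{density} and \eqref{cheb} we get
\[
|\mathcal E_Y|\lesssim\theta^{5/8}Y^{0.99}+Y^{3/2}.
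\]
Summing over dyadic $Y\le R\epsilon$ gives
\[
|\mathcal E|\lesssim R^{-5/4}(R\epsilon)^{0.99}+(R\epsilon)^{3/2}=\epsilon^{1.016}+\epsilon^{1.35}.\qedhere
\]
\end{proof}

\section{Equidistribution of the lattices}\label{sec5}

In this section we are in case (I). Let $\mathcal L=G/SL_4(\Z)$, with its invariant probability measure, and let $K\subset H$ be the image of $SO(2)\times SO(2)$. We use the following consequence of \cite{Rat,DM}, proved in \cite[Theorems 4.4 and 4.5]{EMM1}.

\begin{theorem}\label{emm}
Let $\phi\in C_c(\mathcal L)$, let $\kappa$ be a continuous probability density on $K$, let $\mathcal K\subset\mathcal L$ be compact, and let $\epsilon>0$. There are finitely many closed $H$-orbits of finite volume with the following property. If $\mathcal F\subset\mathcal K$ is compact and disjoint from them, then
\[
\Big|\int_K\phi(g_Rk\Lambda)\kappa(k)\dd k-\int_{\mathcal L}\phi\Big|\le\epsilon
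\]
for all $\Lambda\in\mathcal F$ and all $R\ge R_0(\mathcal F)$.
\end{theorem}

By Borel's density theorem, on each of these orbits some fixed multiple $cq_0$, $c>0$, takes integer values on every lattice. Let $\mathcal U_\eta$ be the open set of lattices on which some quadratic form $q$ with $\|q-cq_0\|<\eta$ takes integer values. It contains the orbit.

\begin{lemma}\label{avoid}
For every $c>0$ and every compact $\mathcal K\subset\mathcal L$,
\[
\lim_{\eta\to0}\ \limsup_{Q\to\infty}\ |\{x\in\cD:\Lambda_Q(x)\in\mathcal K\cap\mathcal U_\eta\}|=0 .
\]
\end{lemma}

\begin{proof}
Lattices in $\mathcal K$ have bases of bounded length. So there is $\eta_1\in(0,\|cq_0\|)$ such that each of them admits at most one integer-valued form within $\eta_1$ of $cq_0$. For a nonzero form $q$ that is integer-valued on $\Z^4$, put
\[
\Theta_q(x)=\|q\circ v_Q(x)^{-1}-cq_0\| ,
\]
the norm being the largest coefficient. These coefficients lie in a finite-dimensional space of real-analytic functions of $x$ that does not depend on $q$ or $Q$. By \cite[Proposition 3.4]{KM} there are $\ell,\beta>0$ such that, on each square $S$ of side at most $\ell$ centered in $\cD$,
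\begin{equation}\label{good}
|\{x\in S:\Theta_q(x)<\theta\sup_S\Theta_q\}|\lesssim\theta^\beta|S| .
\end{equation}

No nonzero quadratic form vanishes at $e_0(x)$ for all $x$ in an open set. Indeed, applying $\partial^2/\partial s_1\partial s_2$ shows that the mixed part of such a form is zero. The other two parts would then be constant along $\gamma$, and no arc of $\gamma$ lies on a conic. By compactness, $\sup_S|q(e_0)|\gtrsim1$ for squares of side $\ell$ and all $q$ as above. One coefficient of $q\circ v_Q^{-1}$ is $Q^2(\det E)^{-1/2}q(e_0)$. Hence, for large $Q$, we have $\sup_S\Theta_q>\eta_1$ on all such squares.

Let $\eta<\eta_1$, and let $x^0$ belong to the set in the lemma, with form $q$. The largest square $S$ centered at $x^0$ on which $\Theta_q\le\eta_1$ has side less than $\ell$, and $\sup_S\Theta_q=\eta_1$. By the choice of $\eta_1$, every other point of the set that lies in $S$ has the same form $q$. By \eqref{good} these points fill a proportion $O((\eta/\eta_1)^\beta)$ of $S$. Besicovitch's covering theorem finishes the proof.
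\end{proof}

\begin{proposition}\label{equi}
Let $\Gamma$ have finite index in $SL_4(\Z)$. For every bounded continuous $\phi$ on $\cD\times G/\Gamma$,
\[
\lim_{Q\to\infty}\int_\cD\phi(x,v_Q(x)\Gamma)\dd x=\int_\cD\int_{G/\Gamma}\phi(x,g)\dd g\dd x ,
\]
where $\mathrm dg$ is the invariant probability measure.
\end{proposition}

\begin{proof}
Lemma \ref{moments} and Mahler's criterion show that no mass escapes. So we may replace $\cD$ by a square $S\subset\cD$ and assume that $\phi$ is independent of $x$ and has compact support.

Suppose first that $\Gamma=SL_4(\Z)$, and let $\epsilon>0$. For small $y$, the Iwasawa decomposition in each factor gives $u_y=b_yk_y$. Here $y\mapsto k_y\in K$ is a local diffeomorphism, and $g_Rb_yg_R^{-1}$ tends to the identity as $y\to0$, uniformly in $R\ge1$. Choose a continuous probability density $\sigma(y)$, supported so near $0$ that $|\phi(g_Ru_y\Lambda)-\phi(g_Rk_y\Lambda)|\le\epsilon$ on its support for all $R\ge1$ and $\Lambda$. Let $\kappa$ be its image on $K$.

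Next choose a compact $\mathcal K$ that contains $\Lambda_Q(x)$ outside a set of $x$ of measure $\epsilon$, for every $Q$. Apply Theorem \ref{emm}, and remove from $\mathcal K$ the sets $\mathcal U_\eta$ of the resulting orbits. By Lemma \ref{avoid}, for small $\eta$ the remaining compact set $\mathcal F$ contains $\Lambda_Q(x)$ outside a set of measure $2\epsilon$, for all large $Q$. Fix $R=R_0(\mathcal F)$. By \eqref{cocycle}, as $Q\to\infty$,
\begin{align*}
\int_S\phi(\Lambda_{RQ}(x))\dd x&=\int_S\int\phi(\Lambda_{RQ}(x+y/Q))\sigma(y)\dd y\dd x+o(1)\\
&=\int_S\int\phi(g_Ru_y\Lambda_Q(x))\sigma(y)\dd y\dd x+o(1)\\
&=|S|\int_{\mathcal L}\phi+O_\phi(\epsilon)+o(1).
\end{align*}
This proves the claim for $SL_4(\Z)$.

For general $\Gamma$, take any weak limit of the normalized image measures on $G/\Gamma$. It projects to the invariant measure on $\mathcal L$, so it is absolutely continuous. By \eqref{cocycle} it is invariant under every $u_y$. Moore's ergodicity theorem shows that it is $\mathrm dg$.
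\end{proof}

\section{Proof of the main theorem}\label{sec6}

We first show that the two ends of the curve contribute little. For a set $A$ of indices define
\[
\|A\|^2=\sum_{l\in\Z}\big(\#\{i\in A:l\le\lambda_i<l+1\}\big)^2 .
\]
Then $\|A\cup A'\|\le\|A\|+\|A'\|$, and $\|A\|^2$ is at most the number of pairs in $A\times A$ with $|\lambda_i-\lambda_j|\le1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\#\{(i,j)\in A\times A':|\lambda_i-\lambda_j|\le L\}\lesssim_L\|A\|\,\|A'\| .
\end{equation}

\begin{lemma}\label{ends}
Let $A_X=\{i:X\le r_i<2X\}$. Then $\|A_X\|\lesssim X$, and
\[
\lim_{\tau\to0}\ \limsup_{X\to\infty}\ X^{-1}\big\|\{i\in A_X:t_i\notin[\tau,\pi/2-\tau]\}\big\|=0 .
\]
\end{lemma}

\begin{proof}
For dyadic $\rho\le1/4$ let $A_{X,\rho}=\{i\in A_X:\rho\le t_i\le2\rho\}$. This set is empty unless $X\rho^3\gtrsim1$, and it has $O(X^2\rho^3)$ elements. Put $Q=\max\{1,X\rho^3\}$. By \eqref{z1}, a pair in $A_{X,\rho}$ with $|\lambda_i-\lambda_j|\le1$ has $|r_i-r_j|\lesssim X^{-1}\rho^{-4}$. Thus \eqref{pairs} applies, in case (II).

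If $Q\ge C_0\rho^{-C_0}$, the bound for $P^*$ and Proposition \ref{tail} give
\[
\|A_{X,\rho}\|^2\lesssim X^2\rho^3+Q^2\rho^{-4}\lesssim X^2\rho^2 .
\]
Otherwise $\rho\lesssim X^{-2\delta}$ with $\delta=1/(2C_0+6)$. With this $\delta$, Lemma \ref{moments} and H\"older's inequality give
\[
\int_\cD(\alpha_1+\alpha_3)\lesssim\rho^{-2},\qquad \int_\cD\alpha_2\lesssim X^\delta\rho^{-3}.
\]
The bound for $P$ then yields $\|A_{X,\rho}\|^2\lesssim Q^2X^\delta\rho^{-5}\lesssim X^2\rho^{1/2}$. In both cases $\|A_{X,\rho}\|\lesssim X\rho^{1/4}$, which is summable over $\rho$.

For an interval $I\subset[1/2,\pi/2]$ we use \eqref{pairs} in case (I), together with Proposition \ref{tail}. As $X\to\infty$,
\[
\|\{i\in A_X:t_i\in I\}\|^2\lesssim X^2\big(|I|+|I|^{2/101}+o(1)\big).
\]
Both assertions follow.
\end{proof}

\begin{theorem}\label{weighted}
For $\chi\in C([0,\pi/2]^2)$ and $\psi\in C_c(\R)$,
\[
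\lim_{T\to\infty}\frac1T\sum_{\substack{i\ne j\\ \lambda_i\le T}}\chi(t_i,t_j)\,\psi(\lambda_i-\lambda_j)=\int_\R\psi\ \iint\chi\dd m\dd m .
\]
\end{theorem}

\begin{proof}
We may assume $\chi,\psi\ge0$. For a nonnegative $\varphi\in C_c(0,\infty)$ put
\[
S(X)=\sum_{i\ne j}\varphi(r_i/X)\,\chi(t_i,t_j)\,\psi(\lambda_i-\lambda_j).
\]
It suffices to show that
\begin{equation}\label{goal}
X^{-2}S(X)\longrightarrow\int_0^\infty2r\varphi(r)\dd r\int_\R\psi\ \iint\chi\dd m\dd m .
\end{equation}
Indeed, $\lambda_i\sim r_i^2$, and by \eqref{cs} and Lemma \ref{ends} the pairs with $r_i\le\epsilon X$ contribute $O(\epsilon^2X^2+1)$. So we can approximate the indicator of $[0,1]$ by functions $\varphi$ and take $T=X^2$. The same two facts allow us to assume that $\chi$ has compact support in $(0,\pi/2)^2$.

We work in case (I), with $J\subset(0,\pi/2)$ and with $\operatorname{supp}\chi$ in the interior of $J^2$. Fix a compactly supported continuous probability density $\sigma$ on $\R^2$, and set
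\[
\Psi_x(\xi)=\varphi(\xi_0)\,\sigma\Big(\frac{\xi_1}{\xi_0},\frac{\xi_2}{\xi_0}\Big)\,\chi(s_1,s_2)\,\psi\big(q_0(\xi)+h(s_1)-h(s_2)\big).
\]
These functions are supported in a fixed compact subset of $\R^4$. For $z=(z_i,z_j)$, Lemma \ref{coord}(2) and \eqref{z2} give, uniformly,
\[
X^2\int_\cD\Psi_x\big(g_XE(x)^{-1}z\big)\dd x=\varphi(r_i/X)\,\chi(t_i,t_j)\,\psi(\lambda_i-\lambda_j)+o(1).
\]
By \eqref{taylor} and \eqref{z2}, the integral and the main term on the right both vanish unless $r_i\asymp X$, $|r_i-r_j|\lesssim1/X$ and $t_i,t_j\in J$. There are $O(X^2)$ such pairs with $i\ne j$, by \eqref{pairs} and Proposition \ref{tail}.

Let $z^0=(\frac d2-1,-\frac14,\frac d2-1,-\frac14)$. For large $X$, every point of $z^0+\Z^4$ for which the integral above is nonzero has the form $(z_i,z_j)$. Hence
\begin{gather*}
X^{-2}S(X)=\int_\cD\Phi_X^*(x)\dd x+o(1),\\
\Phi^*_X(x)=\sum_{z\in(z^0+\Z^4)\setminus(\cP_1\cup\cP_2)}\Psi_x\big(g_XE(x)^{-1}z\big).
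\end{gather*}

Let $\Gamma\subset SL_4(\Z)$ be the stabilizer of $z^0+\Z^4$, a subgroup of finite index. The function
\[
\Phi(x,g)=\sum_{z\in z^0+\Z^4}\Psi_x\big((\det E(x))^{-1/4}gz\big)
\]
is continuous on $\cD\times G/\Gamma$. We have $\Phi_X^*(x)=\Phi(x,v_X(x))$ unless $|x_2|\lesssim1/X$. Proposition \ref{equi} therefore gives, for every $s>0$,
\[
\int_\cD\min\{\Phi_X^*,s\}\dd x\longrightarrow\int_\cD\int_{G/\Gamma}\min\{\Phi,s\}\dd g\dd x .
\]
By \eqref{count2} we have $\Phi_X^*\lesssim\alpha^*(X,\cdot)$. So Proposition \ref{tail} shows that the truncation changes the left side by $O(s^{-0.01})$, uniformly in large $X$. Letting $s\to\infty$, we conclude that
\[
X^{-2}S(X)\longrightarrow\int_\cD\int_{G/\Gamma}\Phi\dd g\dd x .
\]

It remains to evaluate this limit. The mean over $G/\Gamma$ of the counting measure of $g(z^0+\Z^4)$ is a $G$-invariant Radon measure with no atom at $0$. It is therefore a multiple of Lebesgue measure, and large balls show that the multiple is $1$. This is Siegel's mean value formula. It gives
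\[
\int_{G/\Gamma}\Phi(x,g)\dd g=\det E(x)\int_{\R^4}\Psi_x
=\frac{\sin^2s_1\sin^2s_2}{\pi^2}\,\chi(s_1,s_2)\int_0^\infty r\varphi(r)\dd r\int_\R\psi .
\]
Since $\mathrm dx=\frac12\,\mathrm ds_1\,\mathrm ds_2$, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\chi=1$ in Theorem \ref{weighted}, and approximate the indicator of $[8a,8b]$ from above and below. The number of pairs with $\lambda_i\le T$ is $(b-a)T/8+o(T)$. In such a pair $\lambda_j=\lambda_i+O(1)$, so the same holds if we also require $\lambda_j\le T$. Finally $\lambda_N\sim8N$ by \eqref{one}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $a(t)=2\cos^{d-2}t/(d-2)!$. The multiplicity attached to $\lambda_i$ is $\lambda_i^{d/2-1}(a(t_i)+o(1))$. The only exceptions are the eigenvalues with $d=2$ and $n=0$. These are $O(\sqrt T)$ in number and well separated, so they are negligible. Put
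\[
Z(\lambda)=\sum_{\lambda<\lambda_i\le\lambda+L}a(t_i).
\]
By \eqref{one}, the mean of $Z$ over $[1,T]$ tends to $L\int a\dd m$. By \eqref{one} and Theorem \ref{weighted} with $\psi(s)=\max\{L-|s|,0\}$, its mean square tends to
\[
L\int a^2\dd m+\Big(L\int a\dd m\Big)^2 .
\]
The same argument with $a=1$ bounds the mean square of the number of terms in $Z$. So $\lambda^{1-d/2}$ times the increment of $\mathscr N_{\mathscr B}$ differs from $Z$ by a function whose mean square tends to $0$.

The correspondingly normalized increment of the two Weyl terms tends to a constant. By Weyl's law this constant is the limiting mean of $Z$. Hence the limit in the corollary is $L\int a^2\dd m$, as stated.
\end{proof}

\appendix

\section{Olver's expansion of the zeros}\label{appA}

Let $a_k$ be the $k$th zero of the Airy function. For $\zeta<0$ define $z(\zeta)>1$ by $\frac23(-\zeta)^{3/2}=\sqrt{z^2-1}-\operatorname{arcsec}z$. Olver's expansion \cite[9.5.22]{AS} gives
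\[
j_{\nu,k}=\nu z(\zeta)+\nu^{-1}f_1(\zeta)+O(\nu^{-3}),\qquad\zeta=\nu^{-2/3}a_k,
\]
as $\nu\to\infty$, uniformly for $\zeta$ in compact subsets of $(-\infty,0)$. The function $f_1$ is smooth there. With $y=\frac{3\pi}2(k-\frac14)$ we also have \cite[10.4.94, 10.4.105]{AS}
\[
a_k=-y^{2/3}\big(1+\tfrac5{48}y^{-2}+O(y^{-4})\big).
\]
Let $(\nu,k-\frac14)=r\gamma(t)$, with $t$ in a compact subset of $(0,\pi/2)$. Then $\nu\asymp k\asymp r$. The number $\zeta_0=-(y/\nu)^{2/3}$ depends only on $t$, and $z(\zeta_0)=\sec t$. Expanding about $\zeta_0$ gives $j_{\nu,k}=r+h(t)/(2r)+O(r^{-3})$ with a smooth function $h$. Squaring proves \eqref{z2}.

\section{Proof of Lemma \ref{moments}}\label{appB}

We begin with $Q=1$, where only case (II) needs an argument. Write points of $\R^2\times\R^2$ as $(\nu,y,\nu',y')$, and use the coordinates $\nu+\nu'$, $\nu-\nu'$, $y$, $y'$. The rows of $E$ then have sizes $O(1)$, $O(\rho^2)$, $O(\rho^3)$, $O(\rho^3)$, while $\det E\asymp\rho^8$. So, up to bounded index, $\Lambda_1(x)$ is the image of $\operatorname{diag}(\rho^2,1,\rho^{-1},\rho^{-1})\Z^4$ under a bounded matrix with bounded inverse. Hence
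\[
\alpha_1,\alpha_2\lesssim\rho^{-2},\qquad\alpha_3\lesssim\rho^{-1},\qquad f(\Lambda_1(x))\lesssim\rho^{-3}.
\]
Since $g_Q$ shrinks vectors of $\wedge^2\R^4$ by at most a factor $Q$, the last assertion of the lemma follows.

Next let $\mathbb E$ denote the mean over $y\in[-1,1]^2$. We claim that, for $R\ge1$,
\begin{equation}\label{contract}
\begin{aligned}
\mathbb E\,|g_Ru_yw|^{-3/2}&\lesssim R^{-1/2}|w|^{-3/2}&&(w\in\R^4\text{ or }\wedge^3\R^4),\\
\mathbb E\,|g_Ru_yw|^{\delta-1}&\lesssim_\delta R^{-\delta}|w|^{\delta-1}&&(w\in\wedge^2\R^4).
\end{aligned}
\end{equation}
Consider one factor of $H$, acting on $\R^2$. The image of a unit vector has norm $\gtrsim R^{-1/2}$. Its norm is at most $s$ on a set of $y_i$ of measure $O(sR^{-1/2})$. So the mean of the power $-3/2$ of the norm is $O(R^{-1/4})$. This extends to direct sums of copies of $\R^2$. Applying it once for each factor gives the first line, because $\wedge^3\R^4\cong\R^4$ as a representation of $H$.

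For the second line, keep the larger of the components of $w$ in $V_1$ and $V_2$. The image of a unit vector of $V_i$ has norm $\gtrsim1/R$, and one of its coordinates is $R$ times a quadratic polynomial in $y_i$ with coefficients of norm $\asymp1$. So its norm is at most $s$ on a set of measure $O((s/R)^{1/2})$. Integration in $s$ gives the bound $O_\delta(R^{-\delta})$.

Now fix $R$ and a lattice $\Lambda$, and let $L$ attain $\alpha_i(\Lambda)$. If $L$ continues to attain $\alpha_i(g_Ru_y\Lambda)$ for all $y\in[-1,1]^2$, we use \eqref{contract}. Otherwise some other subspace has covolume $O_R(d(L))$. Then \eqref{submod} gives
\[
\alpha_i^2\lesssim_R\alpha_2\quad(i=1,3),\qquad\text{or}\qquad\alpha_2^2\lesssim_R1+\alpha_1\alpha_3\quad(i=2).
\]
Combining the cases,
\[
\mathbb E\,f(g_Ru_y\Lambda)\le C_\delta R^{-\delta}f(\Lambda)+C_{R,\delta}\big(1+\alpha_1+\alpha_2^{3/4}+\alpha_3\big).
\]
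The powers in the last term are smaller than those in $f$. So for a suitable fixed $R=R(\delta)$,
\[
\mathbb E\,f(g_Ru_y\Lambda)\le\tfrac14f(\Lambda)+C .
\]

By \eqref{cocycle}, there is $Q_0=Q_0(\delta)$ such that $f(\Lambda_{RQ}(x+y/Q))\le2f(g_Ru_y\Lambda_Q(x))$ for $Q\ge Q_0$ and $y\in[-1,1]^2$. If $\Sigma'$ is the $2/Q$-neighborhood of $\Sigma$, it follows that
\[
\int_\Sigma f(\Lambda_{RQ}(x))\dd x\le\int_{\Sigma'}\mathbb E\,f(\Lambda_{RQ}(x+y/Q))\dd x\le\frac12\int_{\Sigma'}f(\Lambda_Q(x))\dd x+C'.
\]
We iterate until the parameter falls below $RQ_0$, where $f\lesssim_\delta\rho^{-3}$. The domain is enlarged by $O(1/Q_0)$ in total, which is harmless if $Q_0$ is large. This proves the lemma with $c=\log2/\log R$.

\begin{thebibliography}{99}

\bibitem{AS} M. Abramowitz and I. A. Stegun, \emph{Handbook of mathematical functions}, Dover, 1972.

\bibitem{BY} V. Beresnevich and L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. 231 (2023).

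\bibitem{BT} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London A 356 (1977), 375--394.

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{On the remainder in the Weyl formula for the Euclidean disk}, arXiv:1104.2233.

\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.

\bibitem{EMM1} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.

\bibitem{EMM2} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005), 679--725.

\bibitem{EPT} S. Eswarathasan, I. Polterovich and J. A. Toth, \emph{Smooth billiards with a large Weyl remainder}, arXiv:1304.6440.

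\bibitem{Guo} J. Guo, \emph{A note on the Weyl formula for balls in $\R^d$}, arXiv:1910.01371.

\bibitem{GJWY} J. Guo, T. Jiang, Z. Wang and X. Yang, \emph{Bessel functions and Weyl's law for balls and spherical shells}, arXiv:2412.14059.

\bibitem{Hua} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. 169 (2020), 2045--2077.

\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori}, arXiv:2601.03209.

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

\bibitem{Lut} C. Lutsko, \emph{Poissonian pair correlations for the three-particle Sutherland model}, arXiv:2609.03112.

\bibitem{Maj} P. Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields 92 (1992), 423--464.

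\bibitem{MM} G. Margulis and A. Mohammadi, \emph{Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms}, Duke Math. J. 158 (2011), 121--160.

\bibitem{Mar} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. 158 (2003), 419--471.

\bibitem{Rat} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

\bibitem{Sar} P. Sarnak, \emph{Values at integers of binary quadratic forms}, CMS Conf. Proc. 21 (1997), 181--203.

\bibitem{Sha} N. A. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. 177 (2009), 509--532.

\bibitem{Sin} Ya. G. Sinai, \emph{Poisson distribution in a geometric problem}, Adv. Soviet Math. 3 (1991), 199--214.

\end{thebibliography}

\end{document}
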